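\documentclass[11pt,twoside]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{say}[thm]{}
\newtheorem{exmp}[thm]{Example}

\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\KK}{\mathbb K}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cO}{\mathcal O}

\title{Which Rational Numbers Are $K^2$ of a Stable Surface?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

\begin{say}
For smooth surfaces with ample canonical class, the values of $K^2$ are described by two facts:
\begin{enumerate}
\item every value is a positive integer;
\item every positive integer is a value.
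\end{enumerate}
Let $\KK\subset\mathbb Q$ be the set of values of $K_X^2$ on normal projective surfaces $X$ with log canonical singularities and ample $K_X$. The singular counterpart of (1) is Alexeev's theorem \cite[8.2]{A} that $\KK$ satisfies the descending chain condition (D.C.C.). This paper supplies a counterpart of (2).
\end{say}

\begin{say}
A D.C.C. set has a gap to the right of every point, so $\KK$ cannot contain all large rationals. We show that it comes very close to doing so. A fraction belongs to $\KK$ as soon as it exceeds a threshold which depends on the denominator and grows only as its iterated logarithm. This order of growth is exact.
\end{say}

\begin{say}\label{results}
Put $T(0)=1$ and $T(h+1)=2^{T(h)}$, and let $\log^*x$ be the least $h$ with $x\le T(h)$. We prove the following statements, with an absolute constant $C$.
\begin{enumerate}
\item In any characteristic, every rational number
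\[ p/q\ \ge\ 4\log^*q+C \]
belongs to $\KK$. It is $K^2$ of a surface with only toric and simple elliptic singularities (Theorem~\ref{existence}).
\item In characteristic zero, for every integer $V\ge1$, the open interval $\bigl(V,\,V+1/T(CV)\bigr)$ contains no element of $\KK$ (Theorem~\ref{gap}).
\item Let $\tau(q)$ be the least positive integer such that $\KK$ contains every $p/q\ge\tau(q)$. Then, in characteristic zero,
\[ C^{-1}\log^*q\ \le\ \tau(q)\ \le\ 4\log^*q+C \]
(Corollary~\ref{sharp}).
\end{enumerate}
The main result is (1). The role of (2) is to show that (1) is optimal up to the constants.
\end{say}

\begin{say}
Earlier work on $\KK$ has concentrated on its smallest elements \cite{AM,AL1} and on its accumulation points. Examples of the latter were found by Blache \cite{Bl} and Koll\'ar \cite{Ko}. Urz\'ua and Y\'a\~nez \cite{UY} showed that every positive integer is one. Alexeev and Liu \cite{AL2} characterized the accumulation points and found some of every finite order, and Shao \cite{Sh} found one of infinite order. I know of no earlier estimate for $\tau(q)$.
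\end{say}

\begin{say}
The geometric operation used here is known. One blows up a node of a reduced boundary and leaves some of the new curves out of the boundary, which lowers the volume slightly. It appears in \cite{Li,AL2}, and the analysis of such blowups goes back to \cite[8.5]{A}. What is new is exact arithmetic control of the loss. A single node can absorb a long sum of unit fractions, at the price of a common factor in the denominators which is only quasi-polynomial in the length of the sum. As a result, two nodes suffice to replace a denominator $q$ by one of size $\exp O((\log\log q)^4)$.

The proof of (2) follows the plan of \cite[\S\S7--8]{A} and \cite{HMX1}, combined with the familiar term-by-term method for bounding Egyptian fractions, cf.~\cite{Cu}.
\end{say}

\begin{say}
The ground field is algebraically closed. Its characteristic is arbitrary in sections \ref{s:chains}--\ref{s:existence} and zero in sections \ref{s:model}--\ref{s:gap}. We write $\log$ for the logarithm to base $2$ and $\ln$ for the natural one. All implied constants are absolute.
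\end{say}

\section{Definitions and quoted results}

\begin{defn}
In this paper a \emph{stable surface} is a normal projective surface $X$ with log canonical singularities and ample $K_X$. The volume of a divisor $L$ on a surface is $\vol(L)=\limsup 2h^0(nL)/n^2$. The remaining terminology is that of \cite{KM}.
\end{defn}

\begin{say}[Log canonical models; \cite{F2,Ta}]\label{abundance}
Let $(Y,D)$ be a $\mathbb Q$-factorial projective log canonical surface with $D$ reduced and $K_Y+D$ big. In any characteristic there is a birational morphism $g\colon Y\to X'$ such that $(X',B'=g_*D)$ is log canonical, $K_{X'}+B'$ is ample, and
\[ K_Y+D=g^*(K_{X'}+B')+N \]
with $N$ effective and $g$-exceptional. If $K_Y+D$ is nef, then $N=0$.
\end{say}

\begin{say}[Primes in short intervals; \cite{In}]\label{primes}
As $y\to\infty$, the number of primes in $[y,y+y^{2/3}]$ is asymptotic to $y^{2/3}/\ln y$.
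\end{say}

\begin{say}\label{quoted}
The following facts are needed only for Theorem~\ref{gap}, in characteristic zero.
\begin{enumerate}
\item There is an absolute constant $m$ such that $|mK_X|$ gives a birational map for every stable surface $X$ \cite[1.3]{HMX2}.
\item Let $Y$ be a smooth projective surface, $\Delta$ a reduced curve on it, and $|H|$ a free linear system giving a birational morphism. Then $10\,\Delta\cdot H\le4\vol(K_Y+\Delta+10H)$ \cite[3.2]{HMX1}.
\item Let $f\colon W\to X'$ be a morphism of projective varieties with $W$ smooth. Let $\Theta$ be a $\mathbb Q$-divisor on $W$ with simple normal crossing support and coefficients in $[0,1]$. If $L$ is Cartier and $L-(K_W+\Theta)$ is the pullback of an ample $\mathbb Q$-divisor, then $H^1(X',f_*\cO(L))=0$ \cite[6.3]{F1}.
\item Let $(X',B')$ be a log canonical surface with $B'$ reduced. If infinitely many divisors of log discrepancy $0$ have center $x'$, then $2(K_{X'}+B')$ is Cartier at $x'$. This is read off the classification \cite[4.7, 4.15]{KM}: the germ is a cusp, or a toric germ with its full boundary, or a quotient of one of these by an involution.
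\end{enumerate}
\end{say}

\section{Chains, surfaces and examples}\label{s:chains}

\begin{defn}\label{chain}
A \emph{chain} consists of integers
\[ a_0>a_1>\dots>a_k=1,\qquad 1=d_0<d_1<\dots<d_k\qquad(k\ge0) \]
such that
\[ \gcd(a_i,d_i)=1\quad\text{and}\quad d_{i+1}\equiv d_i \pmod{a_i}\qquad\text{for }0\le i<k. \]
With the convention $1/d_{k+1}=0$, its \emph{defect} is
\[
\delta=\sum_{i=0}^k\frac1{a_i}\Bigl(\frac1{d_i}-\frac1{d_{i+1}}\Bigr)
=\frac1{a_0}+\sum_{i=1}^k\Bigl(\frac1{a_i}-\frac1{a_{i-1}}\Bigr)\frac1{d_i}.
\]
The first expression shows that $0<\delta\le1$.
\end{defn}

\begin{lem}\label{local}
Let $x$ be a node of a simple normal crossing curve $D$ on a smooth surface $Z$. A chain of defect $\delta$ defines a projective toroidal modification $\pi\colon Y\to Z$ at $x$. Let $F=F_0+\dots+F_k$ be its reduced exceptional divisor and $D_Y$ the strict transform of $D$. Over a neighborhood of $x$:
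\begin{enumerate}
\item the two branches of $D_Y$ are disjoint and lie in the smooth locus of $Y$;
\item $K_Y+D_Y=\pi^*(K_Z+D)-F$ and $\pi^*D\ge D_Y+2F$;
\item $-F\cdot F_i>0$ for all $i$, and $-F^2=\delta$.
\end{enumerate}
\end{lem}

\begin{proof}
Define integers by $h_0=0$, $h_{i+1}=h_i+(d_{i+1}-d_i)/a_i$ and $b_i=d_i-h_ia_i$. For $i<k$ one also has $b_i=d_{i+1}-h_{i+1}a_i$. Hence $b_0=1$ and
\[ b_i-b_{i-1}=h_i(a_{i-1}-a_i)>0\qquad(1\le i\le k). \]
The vectors $u_i=(a_i,b_i)$ are primitive, because $\gcd(a_i,b_i)=\gcd(a_i,d_i)=1$, and their slopes increase. Take local equations of the two branches of $D$ as toric coordinates, and let $\pi$ be given by the fan with rays
\[ (1,0),\ u_0,\ \dots,\ u_k,\ (0,1). \]
The first and last cones are unimodular, since $b_0=a_k=1$. This gives (1). Statement (2) follows from the toric formula for the canonical class and from $a_i+b_i\ge2$.

Consider the piecewise linear function equal to $1$ at each $u_i$ and to $0$ on the two axes. On the successive cones it is given by the covectors
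\[ m_i=(h_i/d_i,\ 1/d_i)\quad(0\le i\le k),\qquad m_{k+1}=(1,0). \]
By toric intersection theory, $t_i=-F\cdot F_i$ is determined by the equation $m_{i+1}-m_i=t_i(b_i,-a_i)$. The second coordinate gives
\[ t_i=\frac1{a_i}\Bigl(\frac1{d_i}-\frac1{d_{i+1}}\Bigr)>0. \]
Therefore $-F$ is $\pi$-ample and $-F^2=\sum t_i=\delta$.
\end{proof}

\begin{thm}\label{surface}
Let $\delta_1,\dots,\delta_n$, $n\ge1$, be defects of chains. There is a stable surface $X$, with only toric and simple elliptic singularities, such that
\[ K_X^2=\sum_{j=1}^n(2-\delta_j). \]
\end{thm}

\begin{proof}
Let $Z$ be the square of an elliptic curve. Let $D$ be the union of one fiber of the first projection and $n$ fibers of the second. Then $K_Z=0$, $D$ is ample, $D^2=2n$, and $D$ has $n$ nodes. Apply Lemma~\ref{local} at the $j$-th node with the $j$-th chain. We get $\pi\colon Y\to Z$ with reduced exceptional divisor $F$. The pair $(Y,D_Y)$ is $\mathbb Q$-factorial and log canonical, and
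\[ L=K_Y+D_Y=\pi^*D-F,\qquad L^2=2n-\sum\delta_j>0. \]

The divisor $L$ is positive on the components of $F$ by \ref{local}(3). The curve $D_Y$ is a disjoint union of smooth elliptic curves in the smooth locus of $Y$, so $L$ has degree $0$ on each of them by adjunction. By \ref{local}(2), $L-\frac12\pi^*D$ is effective and supported on $D_Y\cup F$. Hence $L$ is positive on every other curve.

So $L$ is nef and big. The morphism $g\colon Y\to X$ of \ref{abundance} contracts exactly $D_Y$, and $L=g^*K_X$.
\end{proof}

\begin{exmp}\label{trivial}
The chain with $k=0$ is the ordinary blowup. It has defect $1$ and contributes $1$ to $K^2$.
\end{exmp}

\begin{exmp}\label{oneoverq}
For $q\ge2$ the chain $(a_0,a_1)=(2q-1,1)$, $(d_0,d_1)=(1,2q)$ has defect $1/q$.
\end{exmp}

\begin{exmp}
The chain $(a_i)=(5,3,1)$, $(d_i)=(1,11,14)$ has the rays $(5,1)$, $(3,5)$, $(1,11)$ and the defect $\frac15+\frac2{165}+\frac1{21}=\frac{20}{77}$.
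\end{exmp}

\begin{cor}\label{modone}
Let $r>0$ be rational. Suppose that $r+\delta_1+\dots+\delta_s\in\ZZ$ for some defects $\delta_j$ of chains, and that $r\ge2s$. Then $r=K_X^2$ for a surface $X$ as in \ref{surface}.
\end{cor}

\begin{proof}
The number $r-\sum(2-\delta_j)$ is a nonnegative integer. Add that many copies of the chain \ref{trivial}.
\end{proof}

\section{Packing unit fractions into one chain}\label{s:packing}

\begin{say}
We want the terms $(1/a_i-1/a_{i-1})/d_i$ of the defect to be prescribed unit fractions. For this, all the $a_i$ will divide one number $M$, which then appears in the denominators. An obvious choice such as $M=k!$ is too large to be useful. We build the $a_i$ from $O(\log k)$ primes instead.
\end{say}

\begin{lem}\label{divisors}
Let $k$ be a sufficiently large integer and $q$ a positive integer with $\log q\le k$. There are a squarefree integer $M$, prime to $6q$, with $\log M=O((\log k)^2)$, and divisors
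\[ a_0>a_1>\dots>a_{2k}>1 \]
of $M$, such that $\gcd(a_{i-1},a_i)=1$ for all $i$ and the differences $1/a_i-1/a_{i-1}$ strictly increase with $i$.
\end{lem}

\begin{proof}
Put $t=\lfloor\log k\rfloor+1$, $\eta=2^{-t-1}$ and $P=\eta^{-9}$. For $\nu,\epsilon\in\{0,1\}$ and $0\le j<t$, let
\[ y_{\nu j\epsilon}=P\exp\bigl(-\eta(\epsilon2^{j+1}+\nu/t)\bigr)\ \in\ [P/e,P]. \]
For each of these numbers $y$, the interval $[y,y+y^{2/3}]$ contains more than $k^5$ primes by \ref{primes}. The number $6q$ has at most $k+3$ prime factors. So we can pick $4t$ distinct primes $p_{\nu j\epsilon}$, one in each interval, none dividing $6q$. They satisfy
\[ 0\le\ln p_{\nu j\epsilon}-\ln y_{\nu j\epsilon}\le2\eta^3. \]
Let $M$ be their product. Then $\log M\le4t\log(2P)=O(t^2)$.

Write $i\le2k$ in binary as $i=\nu+\sum_{j<t}\epsilon_j2^{j+1}$ and set $a_i=\prod_{j<t}p_{\nu j\epsilon_j}$. Consecutive indices have different $\nu$, so consecutive $a_i$ are coprime. Moreover,
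\[ 1/a_i=P^{-t}e^{i\eta}\bigl(1+O(t\eta^3)\bigr). \]
The first differences of this sequence are $P^{-t}e^{i\eta}(\eta+O(\eta^2))$, and the second differences are $P^{-t}e^{i\eta}(\eta^2+O(t\eta^3))$. Both are positive for large $k$.
\end{proof}

\begin{thm}\label{packing}
Let $k$, $M$, $a_0$ be as in \ref{divisors}. There is a positive integer $G\le9M^3$ with the following property. For any positive integers $n_1,\dots,n_\ell\equiv1\pmod M$ with $1\le\ell\le k$, repetitions allowed, there is a chain of defect
\[ \frac1{a_0}+\frac1G\Bigl(\frac1{n_1}+\dots+\frac1{n_\ell}\Bigr). \]
\end{thm}

\begin{proof}
The number $M$ is squarefree and prime to $6$. So there is an integer $0<u\le6M$, divisible by $6$ and prime to $M$, with
\[ (M/a_0)\,u\equiv1\pmod{a_0}. \]
Put $G=u(9M^2-1)/6$.

Order the $n_j$ so that $n_1\le\dots\le n_\ell$. Keep $a_0,\dots,a_{2\ell-1}$ and replace $a_{2\ell}$ by $1$. Consecutive $a_i$ are still coprime, and the integers $c_i=M/a_i-M/a_{i-1}$ satisfy
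\[ 0<c_1<\dots<c_{2\ell}<M. \]
Set $d_0=1$ and
\[ z_{2j-1}=u(3M-1)n_j,\qquad z_{2j}=u(3M+1)n_j,\qquad d_i=c_iz_i. \]
Note that $z_i\equiv(-1)^iu\pmod M$. We check the conditions of \ref{chain}.

Clearly $d_1>1$. For $1\le i<2\ell$,
\[ \frac{d_{i+1}}{d_i}\ge\Bigl(1+\frac1M\Bigr)\frac{3M-1}{3M+1}>1. \]

Since $a_i$ is prime to its neighbors, it divides $M/a_{i-1}$ and $M/a_{i+1}$. Hence, for $1\le i<2\ell$,
\[ d_{i+1}\equiv-\frac M{a_i}z_{i+1}\equiv\frac M{a_i}z_i\equiv d_i\pmod{a_i}. \]
This residue is prime to $a_i$, because $M$ is squarefree and $z_i$ is prime to $M$. In the same way $d_1\equiv-(M/a_0)z_1\equiv1\pmod{a_0}$, by the choice of $u$. So we have a chain.

The $i$-th term of its defect is $c_i/(Md_i)=1/(Mz_i)$. The terms with $i=2j-1$ and $i=2j$ add up to
\[ \frac1{Mun_j}\cdot\frac{6M}{9M^2-1}=\frac1{Gn_j}.\qedhere \]
\end{proof}

\section{Surfaces with prescribed $K^2$}\label{s:existence}

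\begin{lem}\label{round}
Let $q$ be sufficiently large and $r\in\frac1q\ZZ$. There are two chains, with defects $\delta$ and $\delta'$, and a positive integer $q'$ such that
\[ r+\delta+\delta'\in\tfrac1{q'}\ZZ,\qquad \log q'=O\bigl((\log\log q)^4\bigr). \]
\end{lem}

\begin{proof}
Apply \ref{divisors} and \ref{packing} with $k=\lceil\log q\rceil^2$. Then $\log M=O((\log\log q)^2)$. Put
\[ w=M+1,\qquad\lambda=\lceil\log w\rceil,\qquad\Pi=\prod_{s=0}^{\lambda-1}(1+2^sM). \]
Since $M$ is prime to $q$, there is a positive multiple $Q\le qM$ of $q$ with $Q\equiv1\pmod M$. Let $J$ be the least integer with $w^J\ge Q$. Then $J\lambda=O(\log q+\log M)$, so $1\le J\lambda\le k$ for large $q$.

Any integer $0\le y<w^J$ can be written as
\[ y=\sum_{j=0}^{J-1}\sum_{s=0}^{\lambda-1}\epsilon_{js}2^sw^j,\qquad\epsilon_{js}\in\{0,1\}. \]
For $Q'\in\{1,Q\}$, consider the $J\lambda$ integers
\[ n_{js}=\frac{Q'w^{J-j}\,\Pi}{1+\epsilon_{js}2^sM}\equiv1\pmod M. \]
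Their reciprocals add up to $(y_0+My)/(Q'w^J\Pi)$, where $y_0=\lambda\sum_{j<J}w^j$ does not depend on $y$. By \ref{packing}, for any integers $0\le y,y'<w^J$ there are chains with defects
\[
\delta=\frac1{a_0}+\frac1{G\Pi}\cdot\frac{y_0+My}{Qw^J},\qquad
\delta'=\frac1{a_0}+\frac1{G\Pi}\cdot\frac{y_0+My'}{w^J}.
\]

Write $G\Pi r=x/Q$ with $x\in\ZZ$. The number $M$ is invertible modulo $Q$ and modulo $w^J$. Choose $0\le y<Q$ so that $xw^J+y_0+My=Qz$ for some $z\in\ZZ$. Then choose $0\le y'<w^J$ so that $w^J$ divides $z+y_0+My'$. We get
\[ G\Pi\Bigl(r+\delta+\delta'-\frac2{a_0}\Bigr)=\frac{z+y_0+My'}{w^J}\in\ZZ. \]
So we may take $q'=G\Pi M$, and $\log q'=O((\log M)^2)$.
\end{proof}

\begin{thm}\label{existence}
There is an absolute constant $C$ with the following property. In any characteristic, every rational number $r=p/q\ge4\log^*q+C$ equals $K_X^2$ for a stable surface $X$ with only toric and simple elliptic singularities.
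\end{thm}

\begin{proof}
Put $\zeta(q)=\frac1{10}\log\log q$. Fix an absolute constant $q_0$ so large that, for $q>q_0$, we have $\zeta(q)\ge10$ and Lemma~\ref{round} applies with $\log\log q'\le5\log\log\log q$. Then
\[ \zeta(q')\le\tfrac12\log\bigl(10\,\zeta(q)\bigr)\le\log\zeta(q). \]
So at most $\log^*q$ successive applications of the lemma bring $r$ into $\frac1{q_1}\ZZ$ for some $q_1\le q_0$. Fewer than $q_0$ copies of the chain \ref{oneoverq} of defect $1/q_1$ then bring it into $\ZZ$.

We have used $s\le2\log^*q+q_0$ chains. Now apply \ref{modone}, with $C=2q_0$.
\end{proof}

\section{A model of bounded complexity}\label{s:model}

\begin{say}
From now on the characteristic is zero, and we may work over $\mathbb C$. Fix an integer $V\ge1$ and a stable surface $X$ with $v=K_X^2\le V+1$. Let $\cR=\bigoplus H^0(X,nK_X)$. For a nonzero rational $n$-canonical form $\sigma$ and a prime divisor $u$ over $X$, put
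\[ A_\sigma(u)=1+\ord_u(\sigma)/n. \]
Since $X$ is log canonical, $\sigma\in\cR$ if and only if $A_\sigma\ge0$ everywhere and $A_\sigma\ge1$ on the curves of $X$.
\end{say}

\begin{lem}\label{model}
Put $\Lambda=2^{(V+1)^{c}}$ for a suitable absolute integer $c\ge3$. There are a smooth projective surface $Z$ birational to $X$ and a simple normal crossing curve $D=\sum D_i$ on $Z$ such that:
\begin{enumerate}
\item every curve on $Z$ not in $D$ is a curve on $X$, and therefore $\cR\subset\bigoplus H^0(n(K_Z+D))$;
\item the Picard number $\rho(Z)$, the number of components of $D$, the number of its nodes, and all $-D_i^2$ are at most $\Lambda$;
\item for some $n_0\le\Lambda$ there is $0\ne\sigma_0\in\cR_{n_0}$ which vanishes along $D$ as a section of $n_0(K_Z+D)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $m$ be as in \ref{quoted}(1). Take a log resolution $Y\to X$, with reduced exceptional divisor $\Delta$, on which the moving part $|H|$ of $|m(K_Y+\Delta)|$ is free. Then $e=H^2\le m^2v$. By \ref{quoted}(2), $\Delta\cdot H\le(1+10m)^2v$. A general member of $|H|$ is birational to a plane curve of degree $e$. So its genus is at most $e^2$, and $(K_Y+3H)\cdot H\le e^2$.

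Three general elements $s_0,s_1,s_2\in\cR_m$ define a morphism $\psi\colon Y\to\PP^2$ of degree $e$. Let $\Gamma\subset\PP^2$ be the union of a line, the branch curve of $\psi$, and the one-dimensional part of $\psi(\Delta)$. Its degree is polynomially bounded in $V$.

We now use Jung's method \cite[III.5--6]{BHPV}. Take the minimal simple normal crossing resolution of $\Gamma$ and normalize it in the function field of $X$. The result has only cyclic quotient singularities, of order at most $e$, and they lie over the nodes. Let $Z$ be its minimal resolution, $\psi_Z\colon Z\to\PP^2$ the induced morphism, and $D$ the reduced preimage of $\Gamma$.

A curve on $Z$ not in $D$ maps onto a curve not in $\Gamma$. So it is a curve on $Y$ not in $\Delta$, and (1) follows. For (3), substitute $s_0,s_1,s_2$ in the equation of $\Gamma$.

The number of blowups needed to resolve $\Gamma$ is polynomial in $\deg\Gamma$. Hence the numbers of components and of nodes of $D$ are polynomially bounded in $V$. The coefficients of $\psi_Z^*\Gamma=\sum\mu_iD_i$ are at most exponential in a polynomial of $V$. This divisor is nef, so $-D_i^2\le\sum_{j\ne i}\mu_jD_j\cdot D_i$. Finally, $b_1(Z)$ is at most twice the genus of $H$, and
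\[ \chi_{\rm top}(Z)=e\,\chi_{\rm top}(\PP^2\setminus\Gamma)+\chi_{\rm top}(D) \]
is polynomially bounded from above. So is $b_2(Z)$, and this proves (2).
\end{proof}

\begin{say}\label{truncation}
The divisors of log discrepancy $0$ for $(Z,D)$ are the components of $D$ and the monomial valuations at its nodes. We write the latter as primitive vectors $u=(a,b)$ with $a,b>0$. In both cases put $|u|=\ord_u(D)$; this is $1$ and $a+b$ respectively. Let $S$ be the set of those divisors of log discrepancy $0$ which are curves on $X$. It is finite. All other divisors have log discrepancy at least $1$ for $(Z,D)$. Therefore
\[ \cR_n=\{\sigma\in H^0(n(K_Z+D)) : A_\sigma\ge1\text{ on }S\}. \]

Let $S'\subset S$ be a subset. Let $Y'\to Z$ be the toroidal modification extracting exactly the exceptional members of $S'$. Let $D'$ be the strict transform of those components of $D$ which are not in $S'$. The forms with $A_\sigma\ge1$ on $S'$ make up the section ring of $K_{Y'}+D'$.

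For an integer $R\ge\Lambda$ we apply this to $S(R)=\{u\in S:|u|\le R\}$. We denote the resulting pair by $(Y_R,D_R)$, its ring by $\cR(R)\supset\cR$, and its volume by $v(R)\ge v$. We denote by $N_R$ the divisor $N$ of \ref{abundance} for this pair. Put
\[ s(R)=\#S(R),\qquad d(R)=R^{\,8(\Lambda+s(R))^2}. \]
Note that $s(R)\le\Lambda R^2\le R^3$.
\end{say}

\begin{lem}\label{approx}
If $R\ge2\Lambda$, then $v(R)-v\le6\Lambda(V+1)/R$.
\end{lem}

\begin{proof}
Put $\theta=\Lambda/R\le1/2$. By \ref{model}(3), $A_{\sigma_0}(u)\ge|u|/\Lambda$ for all $u\in S$. Let $n$ be sufficiently divisible and let $\sigma\in\cR(R)$ have degree $(1-\theta)n$. The form $\sigma'=\sigma\sigma_0^{\theta n/n_0}$ satisfies
\[ A_{\sigma'}=(1-\theta)A_\sigma+\theta A_{\sigma_0}. \]
On $S(R)$ both $A_\sigma$ and $A_{\sigma_0}$ are at least $1$. On the rest of $S$ we have $A_\sigma\ge0$ and $\theta A_{\sigma_0}\ge1$. So $\sigma'\in\cR_n$. Hence $v(R)\le(1-\theta)^{-2}v\le(1+6\theta)v$.
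\end{proof}

\begin{lem}\label{denominators}
The number $v(R)$ and the coefficients of $N_R$ have a common denominator which is at most $d(R)$.
\end{lem}

\begin{proof}
Write $s=s(R)$ and $L=K_{Y_R}+D_R$. The surface $Y_R$ has at most $2s$ singular points, each cyclic of order at most $R^2$. So all intersection numbers of Weil divisors on it lie in $\frac1I\ZZ$ for some $I\le R^{4s}$.

The components $C_i$ of $N_R$ have a negative definite intersection matrix $\Omega$. Their number is thus at most $\rho(Y_R)\le\Lambda+s$.

We claim that $-C_i^2\le\Lambda+sR\le R^5$. At most $sR$ blowups of nodes, starting from $Z$, give a smooth surface $Z'$ dominating $Y_R$. It suffices to prove the bound for the strict transform $C_i'\subset Z'$. If $C_i\subset D_R$, it follows from \ref{model}(2). Otherwise $C_i$ has positive discrepancy over the log canonical model of $(Y_R,D_R)$. Then $C_i'$ is contracted by the morphism from $Z'$ to the minimal resolution of that model. This morphism is a composition of fewer than $\rho(Z')\le\Lambda+sR$ blowups, which proves the claim.

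Let $\ell$ be the vector $(L\cdot C_i)$. The coefficients of $N_R$ form the vector $\Omega^{-1}\ell$, and $v(R)=L^2-\ell^{t}\Omega^{-1}\ell$. So $I\,|\det(I\Omega)|$ is a common denominator. By Hadamard's inequality it is at most
\[ R^{4s}\bigl(R^{4s+5}\bigr)^{\Lambda+s}\le d(R).\qedhere \]
\end{proof}

\section{The gap above an integer}\label{s:gap}

\begin{lem}\label{antichain}
If $(a,b)$ and $(a',b')$ are distinct members of $S$ centered at the same node, then $(a-a')(b-b')<0$. In particular, if $u\in S$ is centered at a node $x$, then at most $|u|$ members of $S$ are centered at $x$.
\end{lem}

\begin{proof}
Suppose that $a'\ge a$ and $b'\ge b$. Then $A_\sigma(a',b')\ge A_\sigma(a,b)$ for every $\sigma\in H^0(n(K_Z+D))$. So $S'=S\setminus\{(a',b')\}$ defines the same ring $\cR$, and $X$ is the log canonical model of the pair $(Y',D')$ of \ref{truncation}. But $(a',b')$ is a curve on $X$ and not on $Y'$, which contradicts \ref{abundance}.

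For the last assertion, let $u=(a,b)$. Every other member has first coordinate less than $a$ or second coordinate less than $b$, and no coordinate is repeated.
\end{proof}

\begin{lem}\label{dichotomy}
Let $R\ge\Lambda$ and let $x$ be a node of $D$. Then one of the following is true:
\begin{enumerate}
\item at most $2d(R)$ members of $S$ are centered at $x$;
\item some $\sigma\in\cR(R)_2$ does not vanish at $x$ as a section of $2(K_Z+D)$.
\end{enumerate}
\end{lem}

\begin{proof}
If a member of $S(R)$ is centered at $x$, then (1) holds by \ref{antichain}. So assume that $Y_R\to Z$ is an isomorphism near $x$. Let $\mu$ be the multiplicity at $x$ of the effective divisor $N_R+(D-D_R)$.

Suppose that $\mu>0$. Then $\mu\ge1/d(R)$ by \ref{denominators}. Every $\sigma\in\cR(R)_n$, as a section of $n(K_Z+D)$, vanishes at $x$ to order at least $n\mu$. Hence $A_\sigma(a,b)\ge\mu\min(a,b)$. If $(a,b)\in S$, then $A_\sigma(a,b)=1$ for some $\sigma\in\cR$, because $K_X$ is ample. So $\min(a,b)\le d(R)$, and (1) follows from \ref{antichain}.

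Suppose that $\mu=0$. Let $(X',B')$ be the log canonical model of $(Y_R,D_R)$. Take a log resolution $W$ of $(Y_R,D_R+N_R)$ which near $x$ is the ordinary blowup, with exceptional curve $E$. Let $f\colon W\to X'$ be the induced morphism, put $x'=f(E)$, and write $K_W+B=f^*(K_{X'}+B')$. Let $B^{=1}$ be the sum of the components of $B$ of coefficient $1$; it contains $E$. Put
\[ L=2K_W+B^{=1}+\lceil B\rceil,\qquad\Theta=(B^{=1}-E)+(\lceil B\rceil-B). \]
Then $L-E-(K_W+\Theta)=K_W+B$. By \ref{quoted}(3),
\[ H^1(X',f_*\cO(L-E))=0. \]

All monomial valuations at $x$ have log discrepancy $0$ for $(X',B')$. By \ref{quoted}(4), the sheaf of $2(K_{X'}+B')$ has a generator $\omega$ near $x'$. Over this neighborhood $\operatorname{div}\omega=-2B$. Hence each coefficient of $B$ there is $1$, or $1/2$, or nonpositive. It follows that $2B\le B^{=1}+\lceil B\rceil$, with equality along $E$. Thus $\omega$ is a local section of $f_*\cO(L)$ which is not in $f_*\cO(L-E)$.

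The quotient of these two sheaves is supported at $x'$. By the vanishing above, $L$ has a global section which does not vanish on $E$. The image of $B$ on $Y_R$ is at most $D_R$, so this section lies in $\cR(R)_2$. It has a pole of order exactly $2$ along $E$, which is (2).
\end{proof}

\begin{thm}\label{gap}
In characteristic zero there is an absolute integer $C$ with the following property. If $V\ge1$ is an integer and $X$ is a stable surface with $K_X^2>V$, then $K_X^2\ge V+1/T(CV)$.
\end{thm}

\begin{proof}
We may assume that $v=K_X^2\le V+1$. Define
\[ R_0=12\Lambda(V+1),\qquad R_{j+1}=R_0\,d(R_j). \]
Since $S$ is finite, there is a first index $J$ with $S(R_{J+1})=S(R_J)$. We have $v(R_J)\ge v>V$, so $v(R_J)-V\ge1/d(R_J)$ by \ref{denominators}. On the other hand, by \ref{approx},
\[ v(R_J)-v=v(R_{J+1})-v\le\frac1{2d(R_J)}. \]
Hence $v-V\ge1/(2d(R_J))$. It remains to show that $\log^*d(R_J)=O(V)$.

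The numbers $h_j=\dim\cR(R_j)_2$ do not increase. The system $\cR(R_0)_{2m}$ is birational, and $v(R_0)\le V+2$ by \ref{approx}. Its image is therefore a nondegenerate surface of degree at most $4m^2(V+2)$. This gives
\[ h_0\le\dim\cR(R_0)_{2m}\le4m^2(V+2)+2. \]
So the indices $0,\dots,J$ split into $O(V)$ intervals, on each of which $h_j$ is constant.

Let $[i,j]$ be one of these intervals and put $d=d(R_i)$. Suppose that a member of $S(R_j)$ is centered at a node $x$. Then every element of $\cR(R_j)_2=\cR(R_i)_2$ vanishes at $x$. By \ref{dichotomy} for $R_i$, at most $2d$ members of $S$ are centered at $x$. Therefore
\[ s(R_j)\le\Lambda+2\Lambda d\le d^2. \]
The numbers $s(R_l)$ strictly increase for $l\le J$, so $j-i\le d^2$. For $i\le l\le j$ we have
\[ R_{l+1}\le R_l^{\,1+32d^4}\le R_l^{\,d^5}. \]
Since $R_i\le d$, it follows that $\log R_{j+1}\le d^{\,5(d^2+1)}\log d$. Also $d(R)\le R^{32R^6}$ for all $R\ge\Lambda$. Consequently
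\[ \log^*d(R_{j+1})\le\log^*d(R_i)+O(1). \]
Finally $\log^*d(R_0)=O(V)$ by the definition of $\Lambda$. Summing over the intervals completes the proof.
\end{proof}

\begin{cor}\label{sharp}
In characteristic zero there is an absolute constant $C$ such that $C^{-1}\log^*q\le\tau(q)\le4\log^*q+C$ for all $q\ge2$.
\end{cor}

\begin{proof}
Take an integer $C$ which works in both \ref{existence} and \ref{gap}. The upper bound is \ref{existence}. Put $V=\lfloor(\log^*q-1)/C\rfloor$, so that $q>T(CV)$. If $V\ge1$, then $V+1/q\notin\KK$ by \ref{gap}. So in all cases $\tau(q)\ge V+1\ge C^{-1}\log^*q$.
\end{proof}

\section{Final remarks and open questions}

\begin{say}
The surfaces of Theorem~\ref{existence} have no boundary. So the theorem also holds for the set of volumes of log canonical or semi-log canonical surface pairs with any coefficient set. Passing to the smooth locus, it holds for the logarithmic volumes of smooth open surfaces as well.
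\end{say}

\begin{say}
Our results fall short of a complete description of $\KK$. They do not decide membership below the threshold, and the constants have not been computed. It is not clear whether $\tau(q)/\log^*q$ has a limit. The lower bound is proved only in characteristic zero.
\end{say}

\begin{say}
Our surfaces are not log terminal. The simple elliptic points are what keeps the very negative self-intersections of the components of $D_Y$ out of the formula for $K^2$. Does Theorem~\ref{existence} hold with quotient singularities only?
\end{say}

\begin{say}
Products with curves show that the threshold is at most a constant multiple of $\log^*q$ in every fixed dimension $n\ge2$. The proof of the lower bound uses dimension two, notably in the count of Lemma~\ref{antichain}. The true order of growth for $n\ge3$ is not determined here.
\end{say}

\end{document}
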